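# Good reduction of ramified coverings of the sphere: the threshold $n=p^{5/3}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A rational function of degree $n$ with generic critical values has good reduction at every prime $p>n$. We show that for almost all such functions the true boundary lies much lower, at $p\approx n^{3/5}$. The proportion of functions with good reduction at $p$ is $\exp(-\kappa n/p^{5/3})+o(1)$, uniformly in the odd prime $p$, with an explicit constant $\kappa$. This gives the asymptotic of the genus $0$ Hurwitz numbers in characteristic $p$ for all degrees $n=O(p^{5/3})$. It also shows that a covering has on average about $5.93\,n^{3/5}/\log n$ primes of bad reduction.

## 1 Introduction

Let $h_n$ be the number of $n$-sheeted coverings $\mathbb P^1\to\mathbb P^1$ over $\mathbb C$ with $m=2n-2$ given simple branch points, each counted with weight $1/|\mathrm{Aut}|$. Hurwitz's formula [9] reads
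$$F=\sum_{n\ge1}\frac{h_n}{(2n-2)!}\,q^n=\sum_{n\ge1}\frac{n^{n-3}}{n!}\,q^n .$$
Zvonkine [16] showed that this series, and its analogs in higher genus, belong to one algebra built on the tree function $Y=\sum n^{n-1}q^n/n!$. He proposed coverings with many sheets as a model of 2-dimensional gravity. We use the critical behavior of this model to answer a question in arithmetic.

**Notation 1.1.** For an odd prime $p$, let $h_n^{(p)}$ be the same count over an algebraically closed field of characteristic $p$, with algebraically independent branch points.

Take independent variables $y_1,\dots,y_m$ over $\mathbb Q$ as branch points. For each odd $p$, fix an extension of the $p$-adic Gauss valuation to the algebraic closure of $\mathbb Q(y_1,\dots,y_m)$. A covering has *good reduction* at $p$ if, in a suitable coordinate on the source, it reduces to a separable function of degree $n$. Tame coverings lift uniquely to characteristic $0$ [5, 8]. Hence $h_n^{(p)}/h_n$ is the proportion of coverings with good reduction at $p$.

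**Theorem 1.** *Put*
$$\kappa=\frac{4\,\zeta(5/3)}{3^{1/3}\,\Gamma(1/3)}=2.198\dots$$
*As $n\to\infty$, uniformly over all odd primes $p$,*
$$\frac{h_n^{(p)}}{h_n}=\exp\Bigl(-\kappa\,\frac{n}{p^{5/3}}\Bigr)+o(1).$$

**Theorem 2.** *The average number of odd primes at which an $n$-sheeted covering has bad reduction is asymptotic to*
$$\frac53\,\Gamma\Bigl(\frac25\Bigr)\frac{(\kappa n)^{3/5}}{\log n}.$$
*The proportion of coverings having a bad prime larger than $n^{3/4}\log^2n$ tends to $0$.*

By Grothendieck [8] and Fulton [5], $h_n^{(p)}=h_n$ for $p>n$. For $p\le n$, the published results known to us mostly concern few branch points, or monodromy groups with a cyclic Sylow $p$-subgroup; see Raynaud [13], Wewers [15] and Obus [10]. The closest work is that of Bouw and Osserman [1], who count certain coverings of degree $p$ with four branch points. In the critical range of Theorem 1 the number of branch points is unbounded, and the Sylow $p$-subgroup of $S_n$ has rank of order $p^{2/3}$.

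**SECTION 2** expresses $h_n^{(p)}/h_n$ as the probability that a random weighted tree has no weight divisible by $p$. This is the characteristic $p$ form of the tropical count of Cavalieri, Johnson and Markwig [2], and an instance of what [1] calls good degeneration. It is only a tool here, and we include a short proof.

**SECTION 3** computes the generating series of these trees in terms of Bessel functions. We find that the mean number of edges of weight $k$ is of order $nk^{-5/3}$.

**SECTION 4** contains the proofs of both theorems. The edges with weight divisible by $p$ come in clumps, which are governed by a transient random walk and are asymptotically independent.

**SECTION 5** comments on the exponent and on what remains open.

**List of notation.**

| Symbol | Meaning |
|---|---|
| $n$, $p$ | The degree and the prime; $\nu=n/p^{5/3}$. |
| $k$, $l$ | Weights of edges, sometimes with a sign. |
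| $t$ | A time in $[0,1]$; $\tau=2t-1$ and $\eta=1-\tau^2$. |
| $Y$, $\theta$ | The tree function, $q=Ye^{-Y}$, and $\theta=q\partial_q=\frac{Y}{1-Y}\partial_Y$. |
| $a$ | The number $-\mathrm{Ai}'(0)=3^{-1/3}/\Gamma(1/3)$, so that $\kappa=4a\,\zeta(5/3)$. |
| $c$, $C$ | Positive constants that may change from line to line. |

## 2 Coverings and weighted trees

### 2.1 The count in characteristic $p$

**Definition 2.1.** A *Hurwitz tree* of degree $n$ is a directed tree with positive integer weights $k_e$ on its edges. It has $n$ numbered *sources* and $n$ numbered *sinks*, which are univalent and lie on edges of weight $1$. Its other $m$ vertices are trivalent, and at each of them the incoming and outgoing weights have the same sum. An *ordering* is a numbering of the trivalent vertices that increases along the edges.

**Proposition 2.2.** *For $n\ge2$, the number $(n!)^2h_n$ is the sum of $\prod_ek_e$ over all ordered Hurwitz trees of degree $n$. The number $(n!)^2h_n^{(p)}$ is the same sum over the trees with no weight divisible by $p$.*

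The proof applies a minimum principle to the norm of $df/f$, which is the different function of Cohen, Temkin and Trushin [3].

**Proof.** Let $\mathbb K$ be a complete algebraically closed non-archimedean field of characteristic $p$ or $0$, with trivially valued prime field. Choose algebraically independent branch points with $0<|y_1|<\dots<|y_m|$. A covering $f$ has $n$ simple zeros and $n$ simple poles. We number them, which multiplies the count by $(n!)^2$.

*From a covering to a tree.* Mark the zeros, poles and critical points of $f$ and take the stable reduction of this marked curve. For a component $v$, choose a coordinate $z$ that reduces to a coordinate on $v$, with all marked points in $|z|\le1$. Let $|\cdot|_v$ be the Gauss norm. If $z_j$ are the zeros and poles and $c_i$ the critical points, then
$$\omega=\frac{df}f=\sum_j\frac{\pm\,dz}{z-z_j}=\lambda\,\frac{\prod(z-c_i)}{\prod(z-z_j)}\,dz,\qquad|\omega|_v:=|\lambda|\le1 .$$

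Let $e$ be a special point of $v$. Suppose that its residue disc contains $N_e$ points $z_j$, whose signs add up to $r_e\in\mathbb Z$, and $C_e$ critical points. Put $\ell_e=C_e-N_e+1$. The reduction $\bar\omega_v$ of $\omega/\lambda$ has order $\ell_e-1$ at $e$. Its residue there is the reduction of $r_e/\lambda$; in particular $r_e/\lambda$ is integral. If $e$ is a node with smoothing parameter $t_e$, leading to a component $v'$, then
$$|\omega|_{v'}=|t_e|^{\ell_e}|\omega|_v,\qquad|f|_{v'}=|t_e|^{r_e}|f|_v .$$

On a residue disc with $N_e=0$ we have $|f|=|f|_v$. Since the $|y_i|$ are distinct, all such discs of $v$ together contain $\epsilon_v\le1$ critical points. Let $b_v$ be the number of special points with $N_e>0$. Stability gives $b_v+\epsilon_v\ge3$, and $\deg\bar\omega_v=-2$ gives
$$\sum_{N_e>0}\ell_e=b_v-2-\epsilon_v.\tag{1}$$

Take $v$ with the smallest $|\omega|_v$, and suppose that $|\omega|_v<1$. Then every $r_e$ vanishes in $\mathbb K$. So every special point with $N_e>0$ is a node, and $\bar\omega_v$ has no simple pole, that is, $\ell_e\ne0$. Minimality then gives $\ell_e\le-1$. By (1) we get $2b_v\le3$, which contradicts $b_v\ge2$.

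Thus $|\omega|_v=1$ for all $v$, and $\ell_e=0$ whenever $N_e>0$. Now (1) and stability force $b_v=3$ and $\epsilon_v=1$. The poles of $\bar\omega_v$ are simple, so the corresponding $r_e$ are nonzero in $\mathbb K$. Give each edge the absolute value of the integer $r_e$ as its weight, and direct it towards larger $|f|$. This is a Hurwitz tree, ordered by the critical values, and its weights are nonzero in $\mathbb K$.

*From a tree to coverings.* Fix such an ordered tree. Let $t_e$ be formal coordinates on $\overline{\mathcal M}_{0,2n}$ at the corresponding trivalent curve, indexed by the inner edges, with $t_e=0$ defining the boundary divisors. The curves with this reduction form the punctured polydisc $0<|t_e|<1$.

On each component $v$ of the trivalent curve, $\omega$ has three nonzero residues, and hence one simple zero away from the special points. This zero extends to a section $c_v$ over the polydisc. For an inner edge $e$ from $v$ to $v'$, the ratio $f(c_v)/f(c_{v'})$ is invertible off the boundary. It has order $k_e$ along $t_e=0$ and order $0$ along the other boundary divisors. So it equals $t_e^{k_e}$ times a unit.

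Since $k_e\neq0$ in $\mathbb K$, this unit has a $k_e$-th root, which we absorb into $t_e$. Prescribing the critical values now means solving $t_e^{k_e}=y_v/y_{v'}$ for all $e$, and then fixing the scalar factor of $f$. There are exactly $\prod k_e$ solutions. ◇

### 2.2 Random trees

Put the sources at time $0$ and the sinks at time $1$. Give the trivalent vertices times $t_v\in(0,1)$ that increase along the edges. On such timed trees consider the measure
$$\frac{q^{\#\text{sources}}}{(\#\text{sources})!\,(\#\text{sinks})!}\prod_ek_e\prod_vdt_v .\tag{2}$$
Its total mass is $F$. Restricted to degree $n$ and normalized, it is a probability measure $\mathbb P$. Call an edge *bad* if $p$ divides its weight. By Proposition 2.2,
$$h_n^{(p)}/h_n=\mathbb P(\text{there is no bad edge}).\tag{3}$$
If a series $\Phi$ counts trees with a marked feature, the mean number of such features is $\langle\Phi\rangle_n=[q^n]\Phi\,/\,[q^n]F$.

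## 3 Generating series

### 3.1 How to extract coefficients

In [16], asymptotics are read off from the behavior of a Laurent polynomial in $1-Y$ at $Y=1$. We need a version with error terms for entire functions of $Y$.

Call an entire function $\Phi(Y)$ *flat* if $\Phi'(1)=0$. Then $\theta\Phi$ is entire, and we put
$$\sigma\Phi=(\theta\Phi)'(1).$$
Flat functions form an algebra, and $\sigma(\Phi\Psi)=\Phi(1)\,\sigma\Psi+\Psi(1)\,\sigma\Phi$.

The map $q\mapsto Y$ sends the disc $|q|\le1/e$ onto the Szegő region $\mathcal S=\{|Y|\le1,\ |Ye^{1-Y}|\le1\}$. Its boundary is smooth except for a right angle at $1$.

**Lemma 3.1.** *Let $0<\varepsilon\le1/2$, and let $\Phi$ be entire. Assume one of the following.*

*(a) $|\Phi|\le M\exp(C_0|1-Y|^2/\varepsilon^2)$ for $|Y|\le1+\varepsilon$, and $n\varepsilon^2$ is large in terms of $C_0$.*

*(b) $|\Phi|\le M(1+|1-Y|/\varepsilon)^{-1}$ within distance $\varepsilon$ of $\mathcal S$.*

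*Then*
$$\langle\Phi\rangle_n=n^2\bigl(\Phi'(1)+O(M\varepsilon^{-2}n^{-1/2})\bigr).$$
*If $\Phi$ is flat, then*
$$\langle\Phi\rangle_n=n\bigl(\sigma\Phi+O(M\varepsilon^{-4}n^{-1/2})\bigr),\qquad|\sigma\Phi|\le C\varepsilon^{-3}\max_{|1-Y|\le\varepsilon}|\Phi| .$$

**Proof.** Put $\Psi=\Phi-\Phi(1)-\Phi'(1)(Y-1)$. We have $\langle Y\rangle_n=n^2$ and $[q^n]F\asymp e^nn^{-7/2}$. So the first formula follows from $[q^n]\Psi=O(M\varepsilon^{-2}n^{-2}e^n)$.

In case (a), use
$$[q^n]\Psi=\frac1{2\pi i}\oint_{|Y|=1}\Psi\,(1-Y)\,e^{nY}\frac{dY}{Y^{n+1}}.$$
On the contour, $|e^{nY}|=e^ne^{-n|1-Y|^2/2}$ and $|\Psi|\le CM\varepsilon^{-2}|1-Y|^2e^{C_0|1-Y|^2/\varepsilon^2}$. The bound follows.

In case (b), Cauchy's estimates give $|(\theta\Psi)'|\le CM\varepsilon^{-3}(1+|1-Y|/\varepsilon)^{-2}$ on $\partial\mathcal S$. Hence $\theta\Psi$ has total variation $O(M\varepsilon^{-2})$ on the circle $|q|=1/e$. Its $n$-th Fourier coefficient $ne^{-n}[q^n]\Psi$ is therefore $O(M\varepsilon^{-2}/n)$.

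If $\Phi$ is flat, then $\theta\Phi$ satisfies a hypothesis of the same kind with $CM\varepsilon^{-2}$ and $\varepsilon/2$ in place of $M$ and $\varepsilon$. Apply the first formula to it and use $\langle\theta\Phi\rangle_n=n\langle\Phi\rangle_n$. The bound on $\sigma\Phi$ is Cauchy's estimate. ◇

### 3.2 Trees with one or two stubs

For $k\in\mathbb Z\setminus\{0\}$, a *stub* $(k,t)$ is an extra univalent vertex at time $t$. An edge of weight $|k|$ ends there if $k>0$, and begins there if $k<0$. Let $A_k(t)$ be the mass (2) of the trees with one stub $(k,t)$. Let $G(k,t;l,t')$ be the mass of the trees with two stubs $(k,t)$ and $(l,t')$. Put
$$z_t(w)=w\exp\bigl(tY/w-(1-t)(w+Y)\bigr),\qquad c_r(k,t)=[w^r]\,z_t(w)^k .$$

**Proposition 3.2.** *We have*
$$A_k(t)=\frac{Yc_1(k,t)-c_{-1}(k,t)}k,\qquad G(k,t;l,t')=\sum_{r>0}r\,c_r(k,t)\,c_{-r}(l,t')\quad(t>t').$$

It is well known that the genus $0$ cut-and-join equation is a Burgers equation; see [6, 7], and [14] for solutions of this shape.

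**Proof.** Put $V(z,t)=\sum_{k\ne0}A_k(t)z^{-k}$. Removing the vertex next to the stub gives $\partial_tA_k=k\,[z^{-k}]V^2/2$. Together with the boundary conditions, this says
$$\partial_tV+Vz\partial_zV=0,\qquad V(z,0)=q/z+O(z),\qquad V(z,1)=z+O(1/z).$$
At each order in $q$, only finitely many $A_k$ with $k>0$ are nonzero. The equations determine them in order of decreasing $k$, and then the $A_{-k}$ in order of increasing $k$. So the solution in $\mathbb C((z))[[q]]$ is unique. The same argument applies to the linearized problem below.

Define $V$ instead by $V(z_t(w),t)=w+Y+Y/w$. The right-hand side equals $\partial_t\log z_t$, so the differential equation holds. The boundary conditions follow from $z_0=we^{-w-Y}$ and $z_1=we^{Y/w}$. The equation preserves the constant term in $z$, which is therefore $0$. Thus
$$A_k=\operatorname{Res}\,z^{k-1}V\,dz=-\frac1k\operatorname{Res}\,z_t^k\,dV,$$
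which is the first formula.

A second stub $(l,t')$ produces a solution $\delta V$ of the linearized equation. It jumps by $-z\partial_z(z^l)$ at time $t'$. It has no negative powers of $z$ at time $0$ and no positive powers at time $1$. For any $U$ depending on $w$ alone, $-z\partial_zU$ solves the linearized equation. All the conditions are met by
$$U=\sum_{r<0}c_r(l,t')w^r\quad(t>t'),\qquad U=-\sum_{r\ge0}c_r(l,t')w^r\quad(t<t').$$
Then $G=-\operatorname{Res}z_t^k\,dU$, which is the second formula. ◇

For two stubs of the same sign, the formula extends to $t=t'$ by continuity. We also need the two-sided sum
$$D(k,t;l,t')=\sum_{r\in\mathbb Z}r\,c_r(k,t)\,c_{-r}(l,t').$$
The functions $A$, $G$ and $D$ are entire in $Y$. The next identity is the source of independence in Section 4.

**Proposition 3.3.** *The functions $A_k(t)$ and $D$ are flat. At $Y=1$,*
$$\sigma A_k(t)=k\bigl(tc_1-(1-t)c_0\bigr),\qquad\partial_YG(k,t;l,t')=\sigma A_k(t)\cdot\sigma A_l(t').$$

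**Proof.** Differentiating $z_t^k$ in $Y$ and in $w$ gives
$$d_r:=\partial_Yc_r=k\bigl(tc_{r+1}-(1-t)c_r\bigr),\qquad rc_r=k\bigl(c_r-tYc_{r+1}-(1-t)c_{r-1}\bigr).$$
The cases $r=0,1$ of the second identity yield $\partial_YA_k=(1-Y)c_1$. So $A_k$ is flat and $\theta A_k=Yc_1$.

At $Y=1$ the second identity becomes $rc_r=d_{r-1}-d_r$. Hence $\sigma A_k=c_1+d_1=d_0$, and also $d_{-1}=d_0$. Let tildes refer to the stub $(l,t')$. Then
$$\partial_Y(rc_r\tilde c_{-r})=d_{r-1}\tilde d_{-r}-d_r\tilde d_{-r-1}.$$
This telescopes to $d_0\tilde d_0$ when summed over $r>0$, and to $0$ when summed over $\mathbb Z$. ◇

### 3.3 Edges of a given weight

Put
$$\gamma=\sqrt Y,\qquad s_t=\sqrt{t/(1-t)},\qquad x=\gamma\sqrt\eta,\qquad E_t=\gamma s_te^{-(1-t)Y}.$$
The substitution $w=\gamma s_te^\xi$ gives $z_t=E_te^{\xi-x\sinh\xi}$. Hence the $c_r$ are Bessel functions:
$$c_r(k,t)=E_t^k(\gamma s_t)^{-r}J_{k-r}(kx).\tag{4}$$
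A hat will mean that we have divided by $E_t^k$ for each stub $(k,t)$. For $k>0$, put $P=J_k(kx)$ and $Q=xJ_k'(kx)$. From $J_{k\mp1}(kx)=(P\pm Q)/x$ we obtain
$$\hat A_{\pm k}=\frac{2(Q\mp\tau P)}{k\eta},\qquad\sigma A_{\pm k}=\frac k2E_t^{\pm k}(Q\pm\tau P)\Big|_{Y=1},\tag{5}$$
and therefore
$$\rho_k(t):=\sigma\Bigl(\frac{A_k(t)A_{-k}(t)}k\Bigr)=\frac{2(Q^2+\tau^2P^2)}{k\eta}\Big|_{Y=1}.\tag{6}$$

We use two consequences of Olver's uniform Airy expansions ([11]; [12, §10.20]). First, for $Y=1$ and $\tau=(2/k)^{1/3}u$ with $u$ bounded,
$$P\sim(2/k)^{1/3}\mathrm{Ai}(u^2),\qquad Q\sim-(2/k)^{2/3}\mathrm{Ai}'(u^2).\tag{7}$$
Second, let $v=x^2$, let $b=\sqrt{1-v}$ with $\operatorname{Re}b\ge0$, and put $\Lambda(v)=ve^{2b}/(1+b)^2$. Then for $|v|\le2$ and $k$ large,
$$k^{1/3}|P|+k^{2/3}|Q|\le C\,(1+k^{2/3}|1-v|)^{1/4}\,|\Lambda(v)|^{k/2}.\tag{8}$$

**Lemma 3.4.** *Let $k$ be large, let $0<t<1$, and let $Y$ be within $k^{-2/3}$ of $\mathcal S$. Then*
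$$\eta^{-2}\bigl(k^{1/3}|P|+k^{2/3}|Q|\bigr)\le C\exp\bigl(-ck(|\tau|^3+|1-Y|^{3/2})\bigr).$$

**Proof.** If $v_0=1-\alpha+i\beta\in\mathcal S$, then $(1-\alpha)^2+\beta^2\le e^{-2\alpha}\le1-2\alpha+2\alpha^2$. So $|\beta|\le\alpha$, and $b=\sqrt{1-v_0}$ has $|\arg b|\le\pi/8$. We have
$$\frac{\Lambda(v_0)}{v_0e^{1-v_0}}=\exp\Bigl(-2b^3\int_0^1\frac{y^2\,dy}{1+yb}\Bigr),$$
and $|\arg(b^3/(1+yb))|\le3\pi/8$. Therefore $|\Lambda(v_0)|\le\exp(-c|1-v_0|^{3/2})$.

Let $Y_0\in\mathcal S$ be within $k^{-2/3}$ of $Y$. The region $\mathcal S$ is star-shaped about $0$, so $v_0=\eta Y_0\in\mathcal S$. Since $|\arg(1-Y_0)|\le\pi/4$, we have $|1-v_0|\ge c(\tau^2+|1-Y_0|)$.

Suppose that $|v|\ge1/10$. Then $\eta\ge1/20$. As $(\log\Lambda)'=b/v$, passing from $v_0$ to $v=\eta Y$ changes $k\log|\Lambda|$ by $O\bigl((1+k^{2/3}|1-v_0|)^{1/2}\bigr)$. This is absorbed by the decay, and (8) gives the claim.

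If $|v|\le1/10$, use (8) with $|\Lambda(v)|\le3|v|$ and $|v|\le2\eta$. ◇

**Proposition 3.5.** *Let $N_k$ be the mean number of edges of weight $k$. There are numbers $\beta_k\sim6a\,k^{-5/3}$, independent of $n$, such that for all large $k$ and all $n$,*
$$N_k=n\beta_k+O(n^{1/2}/k),\qquad N_k\le Cn^{7/2}\exp(-ck\,n^{-3/4}).$$
*Moreover, $\int_0^1k\rho_k(t)\,dt\sim2a\,k^{-5/3}$.*

**Proof.** We start with the integral. By (6), (7) and Lemma 3.4,
$$k^{5/3}\int_0^1k\rho_k\,dt\longrightarrow2^{5/3}\int_{\mathbb R}\bigl(\mathrm{Ai}'(u^2)^2+u^2\mathrm{Ai}(u^2)^2\bigr)du=2^{2/3}g''(0),$$
where $g(y)=\int_{\mathbb R}\mathrm{Ai}(y+u^2)^2du$. The equation $(\mathrm{Ai}^2)'''=4y(\mathrm{Ai}^2)'+2\mathrm{Ai}^2$ and an integration by parts give $g'''=4yg'$. Comparing asymptotics at $+\infty$ gives $g'(y)=-2^{-1/3}\mathrm{Ai}(2^{2/3}y)$. So $g''(0)=2^{1/3}a$, and the limit is $2a$.

Trees with a marked edge of weight $k\ge2$ that begins in $[t,t+dt]$ are counted by $\Phi_t\,dt$, where
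$$\Phi_t=\frac{(\partial_tA_k)A_{-k}}k=(Y+2/\eta)\hat A_k\hat A_{-k}+\frac2k(\partial_\tau\hat A_k)\hat A_{-k}.$$
This function is flat. Bessel's equation gives $\partial_\tau P=-k\tau Q/\eta$ and $\partial_\tau Q=-k\tau(1-v)P/\eta$. So (5) and Lemma 3.4 imply, within $k^{-2/3}$ of $\mathcal S$,
$$|\Phi_t|\le Ck^{-10/3}e^{-ck(|\tau|^3+|1-Y|^{3/2})}.\tag{9}$$
In the same way, since $\sigma$ commutes with $\partial_t$,
$$\sigma\Phi_t=(1+2/\eta)\,k\rho_k(t)+O(k^{-2}e^{-ck|\tau|^3}).$$
Apply Lemma 3.1(b) with $\varepsilon=k^{-2/3}$ and integrate over $t$. This gives the first formula, with $\beta_k=\int\sigma\Phi_t\,dt\sim3\cdot2a\,k^{-5/3}$.

Finally, $\Phi_t$ has nonnegative coefficients in $q$, so $[q^n]\Phi_t\le q^{-n}\Phi_t$ for $0<q<1/e$. Take $q=e^{-1-1/n}$, where $1-Y\asymp n^{-1/2}$, and use (9). ◇

Since $N_k=0$ for $k>n$, we obtain, as $p\to\infty$,
$$\mathbb E\,\#\{\text{bad edges}\}\le\bigl(6a\,\zeta(5/3)+o(1)\bigr)\nu+O\bigl(n^{1/2}p^{-1}\log n\bigr).\tag{10}$$
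The constant here is $\frac32\kappa$. The factor $\frac32$ will turn out to be the mean size of a clump of bad edges.

## 4 The probability of good reduction

### 4.1 A random walk

Follow a heavy edge near time $1/2$. Light edges merge with it and split from it, so its weight performs a random walk. By (5), the natural jump rates are
$$\lambda_u=\hat A_u\big|_{Y=1,\,t=1/2}=\frac{2J_{|u|}'(|u|)}{|u|}>0,\qquad u\in\mathbb Z\setminus\{0\}.$$
They are $O(|u|^{-5/3})$. Computing Fourier coefficients by parts, as in Bessel's solution of Kepler's equation, gives
$$\sum_{u\ne0}\lambda_ue^{iu(\varphi-\sin\varphi)}=1+2\cos\varphi.\tag{11}$$
In particular $\sum\lambda_u=3$.

Let $X_T$ be the continuous time walk on $\mathbb Z$ with these rates, started at $0$. Let $\mathcal R_T$ be the set of sites that it reaches by a jump during $[0,T]$. Let $\mathcal R_T'$ be the corresponding set when the same jumps are made in an independent uniformly random order.

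**Lemma 4.1.** *As $T\to\infty$, we have $\mathbb E|\mathcal R_T|\sim2T$ and $\mathbb E|\mathcal R_T\cap\mathcal R_T'|=O(T^{1/2})$.*

**Proof.** By (11) and Fourier inversion,
$$\max_i\mathbb P(X_T=i)=\mathbb P(X_T=0)=\frac1{2\pi}\int_{-\pi}^\pi e^{-2T(1-\cos\varphi)}(1-\cos\varphi)\,d\varphi\le CT^{-3/2}.$$
The integral of $\mathbb P(X_T=0)$ over $T>0$ is $1/2$. A visit to a site lasts $1/3$ on average. So the mean number of visits to $0$ is $3/2$, and the probability of never returning is $2/3$. Counting the sites by their last visits gives $\mathbb E|\mathcal R_T|\sim3T\cdot\frac23$.

For the second claim, give each jump two independent uniform dates in $[0,1]$, one for each order. The dated jumps form a Poisson process. The first walk at date $y$, minus the second at date $y'$, is distributed as $X_{T(y+y'-2yy')}$. By Mecke's formula, the mean number of pairs of jumps, one in each order, that land on the same site is at most
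$$(9T^2+3T)\,CT^{-3/2}\int_0^1\!\!\int_0^1(y+y'-2yy')^{-3/2}\,dy\,dy'.$$
The integral converges. ◇

### 4.2 Blocks

Fix positive integers $B$, $L$, $R$. In Sections 4.2 and 4.3, $p\to\infty$ and $\nu$ is bounded below. Constants written $C_B$ do not depend on $L$ or $R$, provided $p$ is large enough.

Put $\delta=L/p$. A *window* is an interval $[t,t+\delta]$ with $t\in\delta\mathbb Z$ that lies within distance $Bp^{-1/3}$ of $1/2$. A *pattern* is a list of integers $\alpha=(j,i;u_1,\dots,u_r)$ with
$$1\le j\le B,\qquad|i|\le R^2,\qquad1\le r\le R,\qquad0<|u_h|\le R.$$
Put $k_h=jp+i+u_1+\dots+u_h$ and $T=jL$.

**Definition 4.2.** A *block* with pattern $\alpha$ is a connected component, of the following shape, of the part of a tree lying over a window. It consists of a directed path with consecutive weights $k_0,\dots,k_r$ and of $r$ side edges. The $h$-th side edge has weight $|u_h|$. It is incoming if $u_h>0$ and outgoing if $u_h<0$. The $r+2$ edges of the block that leave the window are its *legs*. Two legs are *heavy*, and the side edges are *light*.

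We attach two numbers to a pattern. The first is
$$\mathsf p_\alpha=e^{-3T}\frac{T^r}{r!}\prod_h\lambda_{u_h},$$
the probability that $X$ makes exactly the jumps $u_1,\dots,u_r$ during $[0,T]$. The second, $\pi_\alpha$, is the probability that $i+u_1+\dots+u_h=0$ for some $h\ge1$ after the $u_h$ are randomly permuted. For fixed $j$, summing over $i$ counts sites, so
$$\sum_\alpha\pi_\alpha\mathsf p_\alpha\ \nearrow\ \mathbb E|\mathcal R_T|\le3T\quad(R\to\infty),\qquad\sum_\alpha\pi_\alpha^2\mathsf p_\alpha\le CT^{1/2}.\tag{12}$$

In any block we may permute the side edges along the path, together with everything attached to them, and keep the set of vertex times. The result is again a tree. The measure (2) changes only through the factor $k_1\cdots k_{r-1}$.

Condition on the tree up to such permutations in all of its blocks. The orders in different blocks are then independent and asymptotically uniform. Say that a block is *hit* if one of $k_1,\dots,k_r$ equals $jp$. A block $\mathfrak b$ with pattern $\alpha$ is hit with conditional probability $\pi_{\mathfrak b}=\pi_\alpha+o(1)$, and
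$$\mathbb P(\text{no block is hit})=\mathbb E\prod_{\mathfrak b}(1-\pi_{\mathfrak b}).\tag{13}$$
We will show that $W=\sum_{\mathfrak b}\pi_{\mathfrak b}$ is nearly deterministic.

### 4.3 Two moments

Write $\mathcal E=\exp(Cp|1-Y|^{3/2})$, where $C$ may change from line to line.

**Lemma 4.3.** *Let $|Y|\le2$, and consider stubs obtained by cutting the legs of blocks at the ends of their windows.*

*(i) For a heavy stub, $|\hat A_k|\le C_B\,p^{-5/3}\mathcal E$.*

*(ii) For two stubs, $\hat G=O(\mathcal E)$, unless both are heavy, the later one is positive and the earlier one is negative.*

*(iii) In the excluded case, write the stubs as $(k,t)$ and $(-l,t')$, and put $T'=l(t-t')>0$. Then $\hat G-\hat D=O(\mathcal E)$ and $|\hat D|\le C_B\,p\,T'^{-3/2}\mathcal E$.*

**Proof.** Let $k\asymp p$ be positive. Put $h=Kp^{-1/3}+|1-Y|^{1/2}$ with a constant $K\ge1$, and use
$$J_{k+r}(kx)=\frac1{2\pi}\int_{-\pi}^\pi e^{k(x\sinh\xi-\xi)-r\xi}\,d\varphi,\qquad\xi=h+i\varphi.$$
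With the principal value of $\gamma$ we have $|1-x|\le Ch^2$. Hence $\operatorname{Re}(x\sinh\xi-\xi)\le Ch^3-ch\varphi^2$, and
$$|J_{k+r}(kx)|\le Cp^{-1/3}e^{-rh}\mathcal E\qquad\text{for all }r\in\mathbb Z.\tag{14}$$
The integral for $J_k'$ has an extra factor $\sinh\xi$, so $|Q|\le Cp^{-2/3}\mathcal E$. With (5), this proves (i).

Let $x'$ be the value of $x$ at time $t'$. By (4),
$$\hat G(k,t;l,t')=\sum_{r>0}r\,(s_{t'}/s_t)^rJ_{k-r}(kx)\,J_{l+r}(lx'),\qquad s_{t'}\le s_t.$$
Recall that $J_{-N}(-y)=J_N(y)$. Suppose that both stubs are heavy, and that $k<0$ or $l>0$. Then the order of one Bessel factor increases with $r$. Apply (14) to this factor with $K=2$, and to the other with $K=1$. We get
$$|\hat G|\le C\mathcal E\,p^{-2/3}\sum_{r>0}re^{-rp^{-1/3}}=O(\mathcal E).$$
If a stub is light, its factor decays faster than any exponential in $r$, and the same bound holds. This proves (ii).

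In case (iii),
$$\hat G-\hat D=\sum_{r>0}r\,(s_t/s_{t'})^rJ_{k+r}(kx)\,J_{l+r}(lx').$$
Since $s_t/s_{t'}\le e^{Cp^{-1/3}}$, this is $O(\mathcal E)$ by (14) with $K$ large.

Next, $D$ is the constant term of $z_{t'}^{-l}\,w\partial_w(z_t^k)$, and $z_t=z_{t'}e^{(t-t')(w+Y+Y/w)}$. Putting $w=\gamma s_te^{i\varphi}$ gives
$$\hat D=\frac k{2\pi}\Bigl(\frac{s_{t'}}{s_t}\Bigr)^l\int_{-\pi}^\pi e^{i(k-l)(\varphi-x\sin\varphi)}\,e^{T'\gamma(s_te^{i\varphi}+s_t^{-1}e^{-i\varphi})}(1-x\cos\varphi)\,d\varphi.$$
We have $T'\le C_Bp^{2/3}$, $(s_{t'}/s_t)^l\le e^{-2T'}$ and $s_t+s_t^{-1}=2+O(p^{-2/3})$. We state and use the bound on $\hat D$ only for two blocks with the same $j$, so $|k-l|\le4R^2\le p^{2/3}$. Then
$$|\hat D|\le C_B\,p\,e^{C_Bp^{2/3}|1-Y|}\int_{-\pi}^\pi e^{-2T'(1-\cos\varphi)}\bigl(\varphi^2+|1-Y|+p^{-2/3}\bigr)d\varphi\le C_B\,p\,T'^{-3/2}\mathcal E.$$
◇

Put
$$\mu_j=\lim_{p\to\infty}p^{5/3}\int_{|t-1/2|\le Bp^{-1/3}}jp\,\rho_{jp}(t)\,dt.$$
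By (7), this limit exists and is positive. By the proof of Proposition 3.5, it increases to $2aj^{-5/3}$ as $B\to\infty$.

**Proposition 4.4.** *The mean number of blocks with pattern $\alpha$ is $(1+o(1))\,\nu\mu_j\mathsf p_\alpha/T$. Moreover,*
$$\mathbb E\sum_{\mathfrak b}\pi_{\mathfrak b}^2\le C_B\,\nu L^{-1/2},\qquad\operatorname{Var}W\le C_B\,\nu L^{-1/2}+o(\nu^2).$$

**Proof.** We use Lemma 3.1(a) with $\varepsilon=p^{-2/3}$. Note that $\varepsilon^{-1}n^{-1/2}\to0$.

*One block.* Cut the legs at the ends of the window $[t,t+\delta]$. Trees with a marked block of pattern $\alpha$ over this window are counted by the flat function
$$\Phi_{\alpha,t}=\frac{\delta^r}{r!}\,k_1\cdots k_{r-1}\,A_{k_0}(t)\,A_{-k_r}(t+\delta)\prod_{u_h>0}A_{u_h}(t)\prod_{u_h<0}A_{u_h}(t+\delta).$$
The prefactor is asymptotic to $T^r/(r!\,jp)$. The powers of $E$ combine to $(s_te^{-\delta Y}/s_{t+\delta})^{jp+O(1)}$. This factor is bounded for $|Y|\le2$, and tends to $e^{-3T}$ uniformly on the disc $|1-Y|\le\varepsilon$. The light factors $\hat A_u$ are also bounded, and tend to $\lambda_u$ uniformly on that disc.

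By Lemma 4.3(i) and (5)–(7), we therefore have, uniformly over the windows,
$$\Phi_{\alpha,t}=O(p^{-13/3}\mathcal E),\qquad\sigma\Phi_{\alpha,t}=\mathsf p_\alpha\,\rho_{jp}(t)+o(p^{-7/3}).$$
Lemma 3.1 gives $\langle\Phi_{\alpha,t}\rangle_n=n\,\sigma\Phi_{\alpha,t}+o(np^{-7/3})$. The sum over the $O(p^{2/3})$ windows is a Riemann sum, and gives the first claim. The second claim follows from (12).

*Two blocks.* Split $W$ into $2B$ sums, according to $j$ and to the parity of $t/\delta$. It suffices to bound the variance of each sum. So we consider only blocks with the same $j$, over windows that are equal or not adjacent.

In a tree, the path between two distinct blocks leaves each of them through exactly one leg. So the series for trees with two marked blocks is obtained from $\Phi_{\alpha,t}\Phi_{\alpha',t'}$ as follows. Choose one leg of each block, replace their two factors $A$ by one factor $G$, and sum over the choices.

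If the windows differ, exactly one choice falls under Lemma 4.3(iii). For that choice write $G=(G-D)+D$. Let $\Psi$ be the term containing $D$, and let $\Phi$ be the sum of all the other terms. If the windows coincide, put $\Psi=0$.

Proposition 3.3 and Lemma 4.3 give
$$\Phi'(1)=\sigma\Phi_{\alpha,t}\cdot\sigma\Phi_{\alpha',t'},\qquad\Phi=O(p^{-16/3}\mathcal E).$$
By Lemma 3.1,
$$\langle\Phi\rangle_n=\langle\Phi_{\alpha,t}\rangle_n\langle\Phi_{\alpha',t'}\rangle_n+o(n^2p^{-14/3}).$$
After summation over windows and patterns, these terms contribute the square of the mean, up to $o(\nu^2)$.

The function $\Psi$ is flat. If $d\ge1$ windows lie between the two blocks, then $T'\sim dT$. So $\Psi=O(p^{-13/3}d^{-3/2}\mathcal E)$, and on the disc $|1-Y|\le\varepsilon$ we have
$$|\Psi|\le C_B\,\mathsf p_\alpha\mathsf p_{\alpha'}\,p^{-13/3}(dT)^{-3/2}.$$
For large $p$, Lemma 3.1 then gives
$$|\langle\Psi\rangle_n|\le C_B\,\mathsf p_\alpha\mathsf p_{\alpha'}\,np^{-7/3}(dT)^{-3/2}.$$
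Multiply by the two hitting probabilities. Sum over the patterns using (12), over $d$, and over the at most $2Bp^{2/3}/L$ positions of the first window. The total is at most $C_B\,\nu L^{-1}T^2T^{-3/2}\le C_B\,\nu L^{-1/2}$.

The remaining part of the second moment is the diagonal $\mathbb E\sum\pi_{\mathfrak b}^2$, which is already bounded. ◇

### 4.4 Proofs of the theorems

**Theorem 1.** *As $n\to\infty$, we have $h_n^{(p)}/h_n=e^{-\kappa\nu}+o(1)$, uniformly in the odd prime $p$.*

**Proof.** We estimate the probability (3). By passing to subsequences, we may assume that $p$ is constant, or that $p\to\infty$ and $\nu\to\nu_0\in[0,\infty]$.

*The case of constant $p$.* Let $Z$ be the number of edges of weight $p$ that cross time $1/2$. One such edge is counted by $A_pA_{-p}/p$. As in the proof of Proposition 4.4, ordered pairs of distinct such edges are counted by an entire function whose derivative at $1$ is $\rho^2$. Here
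$$\rho=\rho_p(1/2)=2J_p'(p)^2/p>0.$$
Lemma 3.1 gives $\mathbb EZ\sim n\rho$ and $\mathbb EZ(Z-1)\sim n^2\rho^2$. Hence $\mathbb P(Z=0)\to0$.

*The case $\nu_0=0$.* The right-hand side of (10) tends to $0$, so (3) tends to $1$.

*The case $\nu_0=\infty$.* Take $B=L=R=1$. By Proposition 4.4, $\mathbb EW\asymp\nu$ and $\operatorname{Var}W=o(\nu^2)$. So $W\to\infty$ in probability. By (13), the probability (3) is at most $\mathbb Ee^{-W}\to0$.

*The case $0<\nu_0<\infty$.* We have $|\prod(1-\pi_{\mathfrak b})-e^{-W}|\le\sum\pi_{\mathfrak b}^2$. Thus (13) and Proposition 4.4 give
$$\limsup\,\bigl|\mathbb P(\text{no block is hit})-e^{-\nu_0\kappa'}\bigr|\le C_{B,\nu_0}L^{-1/4},\qquad\kappa'=\sum_\alpha\frac{\mu_j\,\pi_\alpha\mathsf p_\alpha}{T}.$$
Let $R\to\infty$, then $L\to\infty$, then $B\to\infty$. By (12) and Lemma 4.1,
$$\kappa'\longrightarrow\sum_{j\le B}\mu_j\frac{\mathbb E|\mathcal R_{jL}|}{jL}\longrightarrow2\sum_{j\le B}\mu_j\longrightarrow4a\,\zeta(5/3)=\kappa.$$

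It remains to show that the blocks detect almost all bad edges. Given the jumps $u_1,\dots,u_r$ and an index $h\ge1$, exactly one value of $i$ makes $k_h=jp$. By Proposition 4.4, the mean number of bad edges that begin at a vertex of a block therefore tends to
$$\nu_0\sum_{j\le B}\frac{\mu_j}T\sum_{r;\,u_1,\dots,u_r}r\,\mathsf p_\alpha.$$
As $R\to\infty$, the inner sum tends to the mean number of jumps, which is $3T$. As $B\to\infty$, the whole expression then tends to $6a\,\zeta(5/3)\,\nu_0$. By (10), this is an upper bound for the limiting mean number of all bad edges.

So the probability of an undetected bad edge vanishes in the iterated limit, and (3) tends to $e^{-\kappa\nu_0}$. ◇

**Proof of Theorem 2.** The average number of bad odd primes is $\sum_{2<p\le n}(1-h_n^{(p)}/h_n)$. Fix a large $K$.

The primes below $n^{3/5}/K$ contribute $O(K^{-1}n^{3/5}/\log n)$. By (10), the primes above $Kn^{3/5}$ contribute $O(K^{-2/3}n^{3/5}/\log n+n^{1/2}\log^2n)$. To the remaining primes apply Theorem 1 and the prime number theorem. Letting $K\to\infty$, we find that the sum is asymptotic to
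$$\frac{n^{3/5}}{\frac35\log n}\int_0^\infty\bigl(1-e^{-\kappa y^{-5/3}}\bigr)dy=\frac53\,\Gamma\Bigl(\frac25\Bigr)\frac{(\kappa n)^{3/5}}{\log n}.$$

For $p>n^{3/4}\log^2n$, the second bound of Proposition 3.5 gives $1-h_n^{(p)}/h_n\le Cn^{9/2}e^{-c\log^2n}$. The sum of these bounds over $p\le n$ tends to $0$. ◇

## 5 Good reduction and 2-dimensional gravity

This section contains only comments; nothing in it is used above.

The exponent $5/3$ is the decay rate of the Fourier coefficients in (11). It comes from the cusp of the curve $(\varphi-\sin\varphi,\ 1+2\cos\varphi)$. This cusp forms at $Y=1$, the singular point that Zvonkine identifies with pure gravity. The scale $n^{3/4}$ in Theorem 2 agrees with the expected length of the longest critical percolation interfaces on a random surface of area $n$; compare [4].

We have treated only genus $0$ and odd $p$. The genus $g$ series of [16] are singular at the same point, so we expect Theorem 1 to hold with the same $\kappa$ in every fixed genus, but we have not proved this. For $n/p^{5/3}\to\infty$ we have shown only that $h_n^{(p)}/h_n\to0$. The asymptotic of $h_n^{(p)}$ for a fixed prime remains to be found.
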